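# Borel summation of the Painlevé I quantum curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function and wave function produced by topological recursion on any smooth curve $y^2=4x^3+2tx+u$ are Borel summable in every direction without saddle connections. The sums extend to entire functions. Their discrete Fourier transforms converge and give the tau function and the canonical solutions of the Lax pair, for every solution of Painlevé I. We also prove the conjectured formulas for the Stokes multipliers and for the Stokes jump of the partition function.

## 1. Introduction

The first Painlevé equation
$$\hbar\,\partial_tq=p,\qquad \hbar\,\partial_tp=6q^2+t,\qquad H=\tfrac12p^2-2q^3-tq\tag{$P_{\rm I}$}$$
is the compatibility condition of
$$\hbar\,\partial_xY=\begin{pmatrix}p&4(x-q)\\x^2+qx+q^2+\frac t2&-p\end{pmatrix}Y,\qquad \hbar\,\partial_tY=\begin{pmatrix}0&2\\ \frac x2+q&0\end{pmatrix}Y.\tag{1}$$

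**Known results.** Iwaki and Saenz [IS] showed that topological recursion [EO] on a nodal cubic gives a formal solution of (1), attached to the formal solution of $P_{\rm I}$ with no free parameters. This has been improved in two directions.

* *Formal results.* The zero-parameter theory was extended to all six Painlevé equations in [IMS]. Iwaki [I] used smooth cubics to obtain a two-parameter family of formal solutions of (1). General spectral curves are treated formally in [EGMO], and factorial bounds are proved in [BEG].
* *Analytic results in genus zero.* Borel summability is known for the zero-parameter solutions and their wave functions [AMNO, ALM], and for curves of hypergeometric type [IK].

For the smooth cubic, Borel summability, convergence of the Fourier series and the Voros connection formula were conjectured in [I, §5] and [IM, §2.2, (i)–(iii)]. Under these assumptions, [I] computed the Stokes multipliers and [IM] derived a dilogarithm formula for the Stokes jump. The same assumptions are still made in [IT].

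**What is new.** We prove the three conjectures and both formulas. The quantum curve theorem of [IS] thereby becomes an identity between analytic functions, valid for all solutions of $P_{\rm I}$.

**Method.** We first treat $(t,q,p)$ in (1) as independent of $\hbar$, as in the deformed cubic oscillator of [BM]. Iwaki's formal solution inverts the Voros symbols of this system, so an implicit function theorem shows that it is summable. The series of topological recursion are then recovered as averages over a circle, and averaging preserves summability. We use the extended tau function of [LR]. The idea that its quasi-periodicity produces a Fourier series comes from [CLT, IILZ].

## 2. Setting and results

### 2.1 Topological recursion

Let $\Sigma: y^2=Q(x)=4x^3+2tx+u$ be smooth, with $x=\wp(z)$ and $y=\wp'(z)$. Fix any basis $A,B$ of $H_1(\Sigma,\mathbb Z)$ with $A\cdot B=1$. Put
$$\omega_\gamma=\oint_\gamma dz,\quad \eta_\gamma=-\oint_\gamma x\,dz,\quad \kappa=\frac{\omega_B}{\omega_A},\quad \nu=\frac1{2\pi i}\oint_Ay\,dx,\quad \phi=\frac1{2\pi i}\oint_By\,dx .$$
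We use $(t,\nu)$ as coordinates near a fixed curve $(t_*,\nu_*)$.

Let $W_{g,n}$ and $F_g$ be the $A$-normalised correlators and free energies, in the conventions of [I]. Let $S(z)$ be the odd primitive of $y\,dx$, and let $E(z)=\sigma(z)e^{-\eta_Az^2/(2\omega_A)}$. Set $F=\sum_{g\ge0}\hbar^{2g-2}F_g$, $Z=e^F$, and
$$\psi=\frac{\sqrt2\,e^{S/\hbar}}{Q^{1/4}E(z)}\exp\sum_{\substack{n\geq1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\int_0^z\!\!\cdots\!\int_0^zW_{g,n}.$$
The prefactor is the regularised contribution of $W_{0,1}$ and $W_{0,2}$. We regard $\psi$ as a function of $(x,t,\nu)$. A *determination* of $\psi$ is a choice of $z$ and of $Q^{1/4}$.

### 2.2 Summability

Fix a direction $\vartheta$. A series $f=\sum_{m\ge0}f_m(a)\hbar^m$ with holomorphic coefficients is *summable at* $a_*$ if
$$\mathcal Bf=\sum_{m\ge1}f_m(a)\frac{\xi^{m-1}}{(m-1)!}$$
converges near $\xi=0$ and extends holomorphically, with a bound $Ce^{C|\xi|}$, to all $a$ near $a_*$ and all $\xi$ within a fixed distance of $e^{i\vartheta}\mathbb R_{\ge0}$. Its sum is
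$$\mathcal Sf=f_0+\int_0^{e^{i\vartheta}\infty}e^{-\xi/\hbar}\,\mathcal Bf\,d\xi,\qquad \hbar\in D_K=\{\operatorname{Re}(e^{i\vartheta}/\hbar)>K\},$$
for large $K$. Factors such as $e^{F_0/\hbar^2}$ and $e^{S/\hbar}$ are left unchanged by $\mathcal S$.

### 2.3 Stokes geometry

We use the following standard facts [St; BS; GMN, §6].

Trajectories are curves on which $e^{-i\vartheta}y\,dx$ is real. Those issuing from zeros of $Q$ form the Stokes graph, and a *saddle connection* is one joining two zeros. All but finitely many directions are saddle-free.

In a saddle-free direction, the complement of the Stokes graph consists of five half-planes and two strips, called Stokes regions. Their trajectories tend to infinity at both ends, in directions $\arg x=2(\vartheta+\pi j)/5$. Choosing one trajectory per region triangulates a pentagon with vertices $j\bmod 5$. The strips give the diagonals, and each triangle contains one zero of $Q$.

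When $\vartheta$ crosses a direction with exactly one saddle connection, one diagonal flips and the other persists. On each side of that direction, the saddle connection joins the two boundaries of the strip that flips.

If the diagonal from $j-1$ to $j+1$ occurs, lift it to the sheet where $e^{-i\vartheta}y\,dx>0$. The lift is a closed loop through $z=0$, whose class we call $\beta_j$. The two classes so obtained form a basis of $H_1(\Sigma,\mathbb Z)$. Indeed, each strip is crossed by a segment joining two zeros, and the preimages of these two segments are dual to the two classes up to sign.

Put $T=\frac45x^{5/2}+tx^{1/2}$. On a region with an end at $j$, let $\psi_j$ be the determination that has $z\to0$ and $\psi_j\sim x^{-1/4}e^{-(-1)^jT/\hbar}$ at that end.

### 2.4 Classical facts about $P_{\rm I}$

For the following, see [FIKN, KK, PS] and [IILZ, §2]. Take $|\arg\hbar-\vartheta|<\pi/2$.

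For $j\in\mathbb Z$, the $x$-equation in (1) has a unique solution $Y_j$ whose first component satisfies
$$\Psi_j\sim x^{-1/4}e^{-(-1)^jT/\hbar},\qquad \left|\arg x-\tfrac25(\arg\hbar+\pi j)\right|<\tfrac{3\pi}5 .$$
It is entire in $(x,t,q,p)$. The Stokes multipliers $c_j$ are defined by the first of the relations
$$Y_{j+1}=Y_{j-1}+ic_jY_j,\qquad c_{j+5}=c_j,\qquad c_jc_{j+1}=1+c_{j+3}.\tag{2}$$
Along a solution of $P_{\rm I}$, the $Y_j$ satisfy both equations (1) and the $c_j$ are constant. This gives a bijection between solutions of $P_{\rm I}$ and sequences $(c_j)$ satisfying the last two relations.

Every solution $q$ is meromorphic, with $q\sim\hbar^2(t-t_1)^{-2}$ at each pole $t_1$. A tau function, defined by $\hbar^2\partial_t\log\tau=H$, is entire with simple zeros at these poles.

By (2), any nonzero values of $c_j,c_{j+2}$ determine a unique sequence, and hence a unique solution.

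### 2.5 Results

Define a character of $H_1(\Sigma,\mathbb Z)$ by
$$\mu(mA+nB)=(-1)^{m+n}e^{2\pi i(m\nu-n\rho)/\hbar}.$$
In Theorems 1 and 2, $\vartheta$ is any saddle-free direction for the curve $(t_*,\nu_*)$.

**Theorem 1.** The series $\sum_{g\ge2}\hbar^{2g-2}F_g$ is summable at $(t_*,\nu_*)$. For $x_*$ off the Stokes graph, every determination of $e^{-S/\hbar}\psi$ is summable at $(x_*,t_*,\nu_*)$.

**Theorem 2.** For $K$ large and $\hbar\in D_K$, there are entire functions $\mathcal Z(t,\nu)$ and $\mathcal X_j(x,t,\nu)$ with the following properties.

**(a)** $\mathcal Z=\mathcal SZ$ near $(t_*,\nu_*)$, and $\mathcal X_j=\mathcal S(Z\psi_j)$ on each Stokes region with an end at $j$.

**(b)** For $(\nu,\rho)\in\mathbb C^2$, let $q(t;\nu,\rho)$ be the solution of $P_{\rm I}$ with $c_j=\mu(\beta_j)$ for the two diagonals. A tau function of $q$ and its canonical solutions of (1) are given by
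$$\tau=\sum_{k\in\mathbb Z}e^{2\pi ik\rho/\hbar}\mathcal Z(t,\nu+k\hbar),\qquad \tau\,\Psi_j=\sum_{k\in\mathbb Z}e^{2\pi ik\rho/\hbar}\mathcal X_j(x,t,\nu+k\hbar).\tag{3}$$
Both series converge absolutely and locally uniformly for all $(x,t,\nu,\rho)\in\mathbb C^4$.

**(c)** (Voros formula.) Let $R_{jk},R_{kl},R_{lj}$ be the three regions around a zero of $Q$, labelled by their ends. Let $\psi'$ and $\psi''$ be the termwise continuations of $\psi_j$ into $R_{kl}$ from $R_{jk}$ and from $R_{lj}$. Then $\mathcal X_j=\mathcal S(Z\psi')+\mathcal S(Z\psi'')$ on $R_{kl}$.

Identities involving Borel sums of wave functions hold near each $(x_*,t_*,\nu_*)$, on a disc $D_{K'}$ that may depend on $x_*$. For large $k$, the terms of (3) are values of the entire continuations.

**Corollary.** For every $\hbar\ne0$, every solution of $P_{\rm I}$ has a representation (3).

**Theorem 3.** Suppose the direction $\vartheta_0$ has exactly one saddle connection. Let $\gamma=mA+nB$ be the class of its preimage, oriented so that $e^{-i\vartheta_0}\oint_\gamma y\,dx<0$. Let $\mathcal Z^\pm$ correspond to the directions $\vartheta_0\pm\varepsilon$, with $\varepsilon>0$ small. For small $\hbar\in e^{i\vartheta_0}\mathbb R_{>0}$,
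$$\mathcal Z^-=\exp\left(\frac{\operatorname{Li}_2(e^{\mathsf d})+\mathsf d\log(1-e^{\mathsf d})}{2\pi i}\right)\mathcal Z^+,\qquad \mathsf d=\frac{2\pi im\nu}{\hbar}+n\hbar\,\partial_\nu .$$
The same formula holds for $\mathcal X_j^\pm$. The right side is expanded in powers of the operator
$$e^{\mathsf d}f(\nu)=(-1)^{mn}e^{2\pi im\nu/\hbar}f(\nu+n\hbar).$$
The expansion converges locally uniformly everywhere if $n\neq0$, and on $|e^{2\pi im\nu/\hbar}|<1$ if $n=0$.

## 3. Operations on summable series

We include a proof of the following standard lemma.

**Lemma 4.** Summability is preserved by:

1. sums, products, and differentiation and integration over compact paths in the parameters;
2. division by $\hbar$ and inversion of $\hbar\partial_\hbar$, on series with $f_0=0$;
3. substitution $f(a,b(a;\hbar);\hbar)$, where $b$ is summable at $a_*$ and $f$ at $(a_*,b_0(a_*))$;
4. passing to a formal solution $b(a;\hbar)$ of a summable system $f(a,b;\hbar)=0$, provided $\partial_bf_0$ is invertible at $(a_*,b_0(a_*))$.

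Summation commutes with these operations.

*Proof.* Write $f\ll M$ if $M(\hbar)$ is a convergent series with nonnegative coefficients, $|f_0|\le M_0$, and $|\mathcal Bf(a,\xi)|\le\mathcal BM(|\xi|)$ on a domain as in §2.2. Summability is equivalent to $f\ll C/(1-C\hbar)$ for some $C$.

The $\xi$-domain is convex, so convolution along segments shows that $\ll$ respects products. It also respects infinite sums whose majorants add up to a convergent series. By dominated convergence, $\mathcal S$ commutes with such sums.

Items 1 and 2 now follow from Cauchy's estimates and the identity $\mathcal B(\hbar\partial_\hbar f)=\partial_\xi(\xi\mathcal Bf)$.

For 3 and 4, translate so that $b_0=0$. Cauchy's estimates give $f=\sum_kf^{(k)}b^k$ with $f^{(k)}\ll C^{1+|k|}/(1-C\hbar)$, which proves 3.

In 4, multiply by the inverse Jacobian to rewrite the system as $b=\sum_k\Phi^{(k)}b^k$. The $\Phi^{(k)}$ have majorants of the same type, with an extra factor $\hbar$ when $|k|\le1$. The majorant system has a convergent solution by the ordinary implicit function theorem. That solution dominates, term by term, the expansion of $b$ as a sum of products of the $\Phi^{(k)}$. ∎

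## 4. The linear system with frozen coefficients

In this section, $\wp,\zeta,\sigma,Q,S$ and the periods refer to a curve $y^2=4x^3+2tx+U$ near the base curve. We take
$$(q,p)=(\wp(w),\wp'(w)),$$
with $w$ near any point outside the period lattice. Thus $U=2H$, and $(t,U,w)$ are parameters independent of $\hbar$.

Put
$$\Lambda(z)=\frac{\sigma(z+w)e^{-\zeta(w)z}}{\sigma(z)\sigma(w)},\quad m_\pm=\frac{\pm y-p}{2(x-q)},\quad e_\pm=\frac{\sqrt2\,\Lambda(\pm z)}{Q^{1/4}}\binom{1}{m_\pm/2}.$$
The addition formulas give
$$\frac{\Lambda'}{\Lambda}=m_+,\qquad \frac{dm_+}{dz}=2x+q-m_+^2,\qquad \Lambda(z)\Lambda(-z)=q-x.$$
Also $\Lambda\sim1/z$ at $0$, and
$$\Lambda(z+\omega_\gamma)=e^{\eta_\gamma w-\omega_\gamma\zeta(w)}\Lambda(z).\tag{4}$$
The $e_\pm$ are eigenvectors of the first matrix in (1), with eigenvalues $\pm y$. They are holomorphic where $y\ne0,\infty$, and $\det(e_+,e_-)=y/Q^{1/2}=\pm1$.

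Let $k=(6x^2+t)/(2y)$. From $y^2-p^2=4(x-q)(x^2+qx+q^2+t/2)$ one obtains
$$(m_+-k)\,m_-=2x+q-k\,m_+.$$
This says that $de_+/dz$ is proportional to $e_-$. Using the coordinate $s=S(z)$ and the symmetry $z\mapsto-z$, we get
$$\frac{de_\pm}{ds}=-b_\pm e_\mp,\qquad b_+(z)=-b_-(-z)=-\frac{(m_+-k)\Lambda(z)}{y^2\Lambda(-z)}.$$
The $b_\pm$ are holomorphic where $y\neq0,\infty$, since $e_\pm$ is a frame there. They vanish to order five at lattice points.

Consequently
$$Y=e^{s/\hbar+I}(e_++re_-),\qquad I=\int_0^zb_-r\,ds,\tag{5}$$
solves the $x$-equation whenever
$$\hbar\,\partial_sr+2r=\hbar\,(b_+-b_-r^2).\tag{6}$$
Equation (6) has a unique formal solution $r=O(\hbar)$. By recursion, its coefficients vanish to order at least five at lattice points. Hence the coefficients of $b_-r\,ds$ are holomorphic there.

Take a trajectory in a Stokes region, starting at the end $j$. Lift it so that it starts at $z=0$ with $e^{-i\vartheta}ds>0$, and choose $Q^{1/4}$ as for $\psi_j$. Integrate along this lift in (5). If the trajectory is a diagonal of class $\beta$, let $I_\beta$ be the integral over the whole lift.

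**Proposition 5.** The series $r$, $I$ and $I_\beta$ are summable, with $(t,U,w)$ among the parameters, and $\mathcal SY=Y_j$. For each diagonal, with $\beta=\beta_j$,
$$c_j=\exp\Big(\frac1\hbar\oint_\beta y\,dx+\eta_\beta w-\omega_\beta\zeta(w)+\mathcal SI_\beta\Big).\tag{7}$$

*Proof.* We use the Borel-plane method for Riccati equations (compare [N]). Rotate $s$ and $\hbar$ so that $\vartheta=0$.

The inverse function $z(s)$ is holomorphic and avoids the zeros of $y$ on a horizontal strip of fixed width, for all parameters near the base point. On a compact part of the trajectory this follows from continuity. At the two ends it holds because $(s-\mathrm{const})^{-1/5}$ is a local coordinate depending holomorphically on the parameters. On this strip, $|b_\pm|\le C/(1+|s|)$.

For $\varrho=\mathcal Br$, equation (6) becomes
$$\varrho(s,\xi)=\tfrac12b_+(s-\tfrac\xi2)-\tfrac12\int_0^\xi b_-(s-\tfrac{\xi'}2)\,(\varrho*\varrho)(s-\tfrac{\xi'}2,\xi-\xi')\,d\xi' .$$
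Take $s$ in a narrower strip and $\xi$ near $\mathbb R_{\ge0}$. Let $M$ be the maximum of $|b_\pm|$ on the segment $[s-\xi/2,s]$. Iterating the equation uses only values of $b_\pm$ on this segment. By induction, the part of degree $n$ in $b_-$ is bounded by
$$\mathrm{Cat}_n\,(M/2)^{2n+1}\frac{|\xi|^{2n}}{(2n)!},$$
where $\mathrm{Cat}_n\le4^n$ is the Catalan number. So the iteration converges to a holomorphic solution with $|\varrho|\le\frac M2\cosh(M|\xi|)$.

Since $M\le C$ and $M\le C(1+|\xi|)/(1+|s|)$, we obtain
$$|\varrho(s,\xi)|\le \frac{C'e^{C'|\xi|}}{1+|s|}.$$
Thus $b_-\varrho$ is integrable over the whole line, with an exponential bound in $\xi$. This proves summability. It also shows that $\mathcal Sr\to0$ at both ends and that $\mathcal SI\to0$ at the initial end. So $\mathcal SY$ is a recessive solution with the normalisation of $Y_j$, and therefore equals $Y_j$.

Now follow a diagonal from $j-1$ to $j+1$, and let $\mathcal V$ be the right side of (7). Near a lattice point $\omega$ we have $(z-\omega)^{-1}\sim-y/(2x)$. Hence $Q^{-1/4}(z-\omega)^{-1}$ is asymptotic, at both ends, to the same constant times $Q^{1/4}/x$.

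The diagonal and the large counterclockwise arc from $j-1$ to $j+1$ enclose one zero of $Q$. So the continuation of $Q^{1/4}$ along the diagonal is $-i$ times its continuation along the arc. With (4), this gives
$$\Psi_{j-1}\sim-i\,\mathcal V\,x^{-1/4}e^{-(-1)^jT/\hbar}$$
at the end $j+1$. On the other hand, $Y_{j-1}=Y_{j+1}-ic_jY_j$, and $Y_{j+1}$ is recessive there. Hence $c_j=\mathcal V$. ∎

## 5. The formal solution

### 5.1 Results quoted from [EO, I]

We have
$$\partial_tF_0=\frac u2,\quad\partial_\nu F_0=2\pi i\phi,\quad\partial_t\phi=\frac1{\omega_A},\quad\partial_\nu\phi=\kappa,\quad\partial_\nu S|_x=\frac{2\pi iz}{\omega_A}.$$
Give $t,\nu,\hbar$ the weights $4,5,5$. Then $F_g$ is homogeneous of weight $10-10g$ for $g\ne1$, and $e^{F_1}$ is homogeneous.

Introduce an independent variable $v$, which stands for $(\rho+\phi)/\hbar$. Define
$$Z_k=e^{-2\pi ik\phi/\hbar}\frac{Z(t,\nu+k\hbar)}{Z(t,\nu)},\qquad\Theta=\sum_ke^{2\pi ikv}Z_k,$$
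$$\hat\tau=Z\Theta,\qquad \hat\Psi=\Theta^{-1}\sum_ke^{2\pi ikv}Z_k\,\psi(x,t,\nu+k\hbar).$$
Each $\hbar$-coefficient of $Z_k$ is $e^{\pi ik^2\kappa}$ times a polynomial in $k$. So $\Theta$ and $e^{-S/\hbar}\hat\Psi$ are power series in $\hbar$ with coefficients 1-periodic in $v$. The leading term of $\Theta$ is $\sum_k e^{\pi ik^2\kappa+2\pi ikv}$, which has no real zeros. By construction,
$$\int_0^1\Theta\,dv=1,\qquad\int_0^1e^{-2\pi iv}\Theta\,dv=Z_1,\qquad\int_0^1\Theta\hat\Psi\,dv=\psi.\tag{8}$$

The partial derivatives in the variables $(t,\nu,\rho)$ act as
$$D_t=\partial_t+(\hbar\omega_A)^{-1}\partial_v,\qquad D_\nu=\partial_\nu+\hbar^{-1}\kappa\,\partial_v,\qquad D_\rho=\hbar^{-1}\partial_v .$$
Put $\hat H=\hbar^2D_t\log\hat\tau=u/2+O(\hbar)$, $\hat q=-D_t\hat H$ and $\hat p=\hbar D_t\hat q$. These are power series in $\hbar$.

**Iwaki's theorem** [I, Main Theorem and Theorems 3.9, 4.8]. *The pair $(\hat q,\hat p)$ solves $P_{\rm I}$, and $\hat\Psi$ is the first component of a formal solution of (1) with these coefficients. Termwise continuation $z\mapsto z+\omega_\gamma$ multiplies $Q^{1/4}\hat\Psi$ by $\mu(\gamma)$.*

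The signs in $\mu$ appear because we have factored out the multivalued $Q^{-1/4}$. They are fixed by the leading order:
$$E(z+\omega_A)=-E(z),\qquad E(z+\omega_B)=-e^{-\pi i\kappa-2\pi iz/\omega_A}E(z).$$

### 5.2 The differential of $\log\hat\tau$

Following [LR], put
$$G_\delta=\tfrac15\big(4t\,\delta H+3\hbar p\,\delta q-2\hbar q\,\delta p\big)$$
for a derivation $\delta$ in the parameters of a solution of $P_{\rm I}$. Differentiation using $P_{\rm I}$ gives $\partial_tG_\delta=\delta H$. Write $\hat G_\nu,\hat G_\rho$ for these expressions evaluated on $(\hat q,\hat p,\hat H)$ with $\delta=D_\nu,D_\rho$.

**Lemma 6.** We have
$$\hat H=\tfrac12\hat p^2-2\hat q^3-t\hat q,\qquad\hbar^2D_\nu\log\hat\tau=\hat G_\nu,\qquad\hbar^2D_\rho\log\hat\tau=\hat G_\rho-2\pi i\nu .$$

*Proof.* Take the identities in order, and let $f=\sum f_m\hbar^m$ be the difference of the two sides. In each case $D_tf=0$, that is, $\partial_vf_{m+1}=-\omega_A\partial_tf_m$. The lowest coefficient is therefore independent of $v$. If $f_m$ is independent of $v$, then periodicity of $f_{m+1}$ forces both sides of this relation to vanish. So $f$ depends only on $\nu$ and $\hbar$.

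The shift $\nu\mapsto\nu+\hbar$ at fixed $\rho$ sends $v$ to $v+\kappa+O(\hbar)$, and acts on our series by Taylor expansion. Reindexing the sum shows that it multiplies $\hat\tau$ by $e^{-2\pi i\rho/\hbar}$. It therefore fixes $\hat H,\hat q,\hat p$ and $f$. From $(e^{\hbar\partial_\nu}-1)f=0$ we get $\partial_\nu f=0$.

Thus $f$ has constant coefficients. In the first identity it has weight $6$, so it vanishes. In the other two it has weight $5$, so it is a multiple of $\hbar$. But $\hat\tau$, and hence $f$, is invariant under $(\hbar,v)\mapsto(-\hbar,-v)$. So $f=0$. ∎

## 6. Proof of Theorem 1

**Step 1: formal identification.** Work near $(t_*,\nu_*,v_*)$ with $v_*$ real. By Lemma 6, $(\hat q,\hat p)$ is a formal point of the curve with $U=2\hat H=u+2\hbar\hat h$, for a power series $\hat h$. Its leading term is a finite point of $\Sigma$. So $(\hat q,\hat p)=(\wp(\hat w),\wp'(\hat w))$ on that curve, for a power series $\hat w$.

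Substitute $U=u+2\hbar\hat h$ and $w=\hat w$ in (5), and re-expand at fixed $x$. We claim that the first component is $\hat\Psi$, in the determination belonging to $\psi_j$.

Both series solve the same second-order equation and have the form $e^{S/\hbar}$ times a power series. The Riccati recursion determines the logarithmic derivative of such a solution, so their ratio is independent of $x$. As $z\to0$, both equal $x^{-1/4}e^{S/\hbar}(1+O(x^{-1/2}))$ coefficient by coefficient. This is because the singular and constant terms of their logarithms do not depend on $U,w$ or on $\nu$. So the ratio is $1$.

**Step 2: inversion of the Voros symbols.** For each of the two diagonal classes $\beta=mA+nB$, set
$$L_\beta(t,\nu,h,w;\hbar)=\frac1\hbar\oint_\beta(y_U-y_u)\,dx+\eta_\beta w-\omega_\beta\zeta(w)+I_\beta .$$
Here $U=u+2\hbar h$, the subscript on $y$ indicates the curve, and the last three terms refer to the curve $U$. By Proposition 5 and Lemma 4, $L_\beta$ is summable. Its leading term is
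$$\omega_\beta(h-\zeta(w))+\eta_\beta w.$$
For the two classes $\beta,\beta'$, the Jacobian of the leading terms with respect to $(h,w)$ is $\omega_\beta\eta_{\beta'}-\omega_{\beta'}\eta_\beta$. This equals $\pm2\pi i$ by Legendre's relation.

Continue the identity of Step 1 to the far end of the diagonal. Comparing (4) and (5) with Iwaki's theorem gives
$$\exp L_\beta(t,\nu,\hat h,\hat w;\hbar)=\mu(\beta)\,e^{-\oint_\beta y_u\,dx/\hbar}=(-1)^{m+n}e^{-2\pi inv}.\tag{9}$$
The right side does not involve $\hbar$. By Lemma 4(4), $\hat h$ and $\hat w$ are summable at $(t_*,\nu_*,v_*)$. Hence so are $\hat q,\hat p,\hat H$.

By Step 1 and Proposition 5, $e^{-S/\hbar}\hat\Psi$ is summable for the determinations attached to the two ends of any Stokes region. These lie on opposite sheets. Any other determination differs from one of them by a period. By Iwaki's theorem, this multiplies $e^{-S/\hbar}\hat\Psi$ by a constant times a power of $e^{2\pi iv}$. So all determinations are summable.

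**Step 3: averaging.** By Lemmas 4 and 6,
$$\partial_v\log\Theta=\hbar^{-1}(\hat G_\rho-2\pi i\nu)$$
is summable at every real $v_*$. By compactness this holds uniformly near $[0,1]$. Hence $\Theta(v)/\Theta(0)$ is summable. By (8), its integral over $[0,1]$ is $1/\Theta(0)$. Therefore $\Theta$ is summable, and the last identity in (8) shows that $e^{-S/\hbar}\psi$ is summable.

The series
$$\hbar^2\partial_tF=\hat H-\hbar^2D_t\log\Theta,\qquad\hbar^2\partial_\nu F=\hat G_\nu-\hbar^2D_\nu\log\Theta$$
are now summable as well. For $F_{\ge2}=\sum_{g\ge2}\hbar^{2g-2}F_g$, homogeneity gives
$$5\hbar\partial_\hbar F_{\ge2}=-(4t\partial_t+5\nu\partial_\nu)F_{\ge2}.$$
By Lemma 4(2), $F_{\geq2}$ is summable. ∎

## 7. Proof of Theorem 2 and the Corollary

**Step 1: local sums.** Choose a small ball $V$ around $(t_*,\nu_*)$, a small $\epsilon>0$ and a large $K$. For $\hbar\in D_K$, put $v=(\rho+\phi)/\hbar$ and
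$$\mathcal U=\{(t,\nu,\rho):(t,\nu)\in V,\ |\operatorname{Im}v|<\epsilon\}.$$
This set is open and connected. On it, $\tau_{\rm loc}=\mathcal SZ\cdot\mathcal S\Theta$ is holomorphic, nonzero and $\hbar$-periodic in $\rho$.

Summation commutes with the operations of §6. So $(\mathcal S\hat q,\mathcal S\hat p)$ solves $P_{\rm I}$, and $\mathcal S\hat\Psi=\Psi_j$ for the determination belonging to $\psi_j$. By (7) and (9), $c_j=\mu(\beta_j)$ for both diagonals. Thus $\mathcal S\hat q=q(t;\nu,\rho)$ on $\mathcal U$.

Lemma 6 then gives $d\log\tau_{\rm loc}=\Xi$, where
$$\Xi=\hbar^{-2}\big(H\,dt+G_{\partial_\nu}d\nu+G_{\partial_\rho}d\rho-2\pi i\,\nu\,d\rho\big)\tag{10}$$
is formed from the family $q(t;\nu,\rho)$.

**Step 2: $\tau_{\rm loc}$ extends to an entire function.** Let $\mathcal O\subset\mathbb C^3$ be the set where $t$ is not a pole of $q(\cdot\,;\nu,\rho)$.

At fixed $t$, the map from $(q,p)$ to the two diagonal multipliers is holomorphic. By §2.4 it is injective where both are nonzero, so it is locally biholomorphic there. Hence $\mathcal O$ is open and $q,p,\Xi$ are holomorphic on it. The set $\mathcal O$ is connected, since its fibres over $\mathbb C^2$ are complements of discrete sets. As $d\Xi=0$ on $\mathcal U$, it follows that $d\Xi=0$ on $\mathcal O$.

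Over a small ball $W\subset\mathbb C^2$, choose $t_0$ with $\{t_0\}\times W\subset\mathcal O$, and a primitive $f$ of $\Xi|_{t=t_0}$. The function
$$\exp\Big(f+\hbar^{-2}\int_{t_0}^tH\,dt\Big)$$
is holomorphic near $\{t_0\}\times W$ and entire in $t$ for each point of $W$. By Hartogs' lemma it is holomorphic on $\mathbb C\times W$. Its logarithmic differential is $\Xi$, and this determines it up to a constant factor.

Since $\mathbb C^2$ is simply connected, these functions glue to an entire function $\tau$. We normalise it to equal $\tau_{\rm loc}$ on $\mathcal U$.

**Step 3: Fourier expansion.** By the identity theorem, $\tau$ is $\hbar$-periodic in $\rho$. So
$$\tau=\sum_ke^{2\pi ik\rho/\hbar}\tau_k(t,\nu),$$
with entire coefficients and with absolute, locally uniform convergence. Summing (8) gives $\tau_0=\mathcal SZ(t,\nu)$ and $\tau_1=\mathcal SZ(t,\nu+\hbar)$ near $(t_*,\nu_*)$. Define $\mathcal Z=\tau_0$.

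The solution $q$ is $\hbar$-periodic in $\nu$, so (10) gives
$$\tau(t,\nu+\hbar,\rho)=Ce^{-2\pi i\rho/\hbar}\tau(t,\nu,\rho)$$
for a constant $C$. Equivalently, $\tau_k(t,\nu+\hbar)=C\tau_{k+1}(t,\nu)$. The case $k=0$ shows that $C=1$. Hence $\tau_k=\mathcal Z(t,\nu+k\hbar)$ for all $k$.

**Step 4: wave functions.** The function $\Psi_j$ is holomorphic on $\mathbb C\times\mathcal O$ and $\hbar$-periodic in both $\nu$ and $\rho$. By (1),
$$\hbar^2\partial_t^2\Psi_j=(x+2q)\Psi_j.$$
A pole of $q$ is a regular singular point of this equation, with exponents $-1$ and $2$. Since $\Psi_j$ is single-valued, it has at most a simple pole there. So $\tau\Psi_j$ is entire in $t$, and hence entire on $\mathbb C^4$ by Hartogs' lemma.

The product $\tau\Psi_j$ has the same quasi-periodicity as $\tau$. Defining $\mathcal X_j$ as its zeroth Fourier coefficient therefore gives (3). The last identity in (8) gives $\mathcal X_j=\mathcal S(Z\psi_j)$. This proves (a) and (b).

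**Step 5: the Voros formula.** Let $\hat Y_j,\hat Y',\hat Y''$ be the formal vector solutions built from $\psi_j,\psi',\psi''$.

Passing from $R_{jk}$ to $R_{kl}$ crosses a Stokes curve that ends at $k$. So $\hat Y_k$ continues to $\hat Y_k$, while $\hat Y_j$ continues to $\hat Y'$ on the sheet of $\hat Y_l$. By Iwaki's theorem, $\hat Y'=\alpha'\hat Y_l$, where $\alpha'$ is a root of unity times a value of $\mu$.

Determinants of pairs of solutions are independent of $x$. Hence $\det(\hat Y_j,\hat Y_k)=\alpha'\det(\hat Y_l,\hat Y_k)$. Summing each side in its own region gives
$$\det(Y_j,Y_k)=\alpha'\det(Y_l,Y_k).$$
In the same way, $\hat Y''=\alpha''\hat Y_k$ and $\det(Y_j,Y_l)=\alpha''\det(Y_k,Y_l)$.

The solutions $Y_k,Y_l$ are independent, since one grows where the other decays. So
$$Y_j=\alpha'Y_l+\alpha''Y_k=\mathcal S\hat Y'+\mathcal S\hat Y''$$
on $R_{kl}$. Multiplying by $\tau$ and applying (8) proves (c). ∎

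**Proof of the Corollary.** Every solution has $c_jc_{j+2}\ne0$ for some $j$. Indeed, if some multiplier vanishes, say $c_0=0$, then (2) gives $c_2=c_3=-1$ and $c_1+c_4=-1$. So $c_1c_3\neq0$ or $c_2c_4\ne0$.

Take $\vartheta=\arg\hbar$ and a curve that is saddle-free in this direction. Consider the scalings $(t,u)\mapsto(\lambda^4t,\lambda^6u)$.

* For $\lambda^5=1$, they rotate the Stokes graph and realise all five triangulations. Choose the one whose diagonals correspond to $c_j,c_{j+2}$.
* For $\lambda>0$, they preserve the triangulation and replace $D_K$ by $\lambda^5D_K$. This disc contains the given $\hbar$ when $\lambda$ is large.

Finally, $\beta_j,\beta_{j+2}$ form a basis. So $(\mu(\beta_j),\mu(\beta_{j+2}))$ takes every value in $(\mathbb C^*)^2$ as $(\nu,\rho)$ varies, and Theorem 2(b) applies. ∎

## 8. Proof of Theorem 3

**Step 1: the change of coordinates.** We derive the formula of [DDP] in our conventions, from the flip, as in [GMN].

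Let $\beta^\pm$ be the classes of the flipping diagonal for $\vartheta_0\pm\varepsilon$, and let $\beta^0$ be the class of the other diagonal. By (2), the corresponding multipliers satisfy
$$c^+c^-=1+c^0.\tag{11}$$
In the coordinate $e^{-i(\vartheta_0\pm\varepsilon)}s$, the loop $\beta^\pm$ runs to the right. The cycle $\gamma$ crosses it upwards for the sign $+$ and downwards for the sign $-$. Thus $\beta^\pm\cdot\gamma=\pm1$, while $\beta^0\cdot\gamma=0$. It follows that $\gamma$ is primitive, $\beta^0=\pm\gamma$, and $\beta^++\beta^-\in\mathbb Z\gamma$.

Apply (7) with fixed $(t,U,w)$ on the base curve, and let $\hbar\to0$ in the direction $\vartheta_0$. Comparing exponential orders in (11) shows that
$$\beta^++\beta^-=0\ \text{ if }\beta^0=\gamma,\qquad \beta^++\beta^-=-\gamma\ \text{ if }\beta^0=-\gamma.$$
In both cases, (11) says that two characters $\mu^\pm$ describe the same solution when
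$$\mu^+(\delta)=\mu^-(\delta)\,(1+\mu^-(\gamma))^{\delta\cdot\gamma}\qquad\text{for all }\delta\in H_1(\Sigma,\mathbb Z).$$

Put $a=2\pi i\nu/\hbar$ and $b=2\pi i\rho/\hbar$. Since $m,n$ are coprime,
$$X:=-\mu(\gamma)=(-1)^{mn}e^{ma-nb}.$$
On the half-space $|X|<1$, put $\ell=\log(1-X)$. The solution with coordinates $(a,b)$ on the $-$ side then has coordinates $(a+n\ell,b+m\ell)$ on the $+$ side.

**Step 2: the tau functions.** The last term of (10) is $-a\,db/2\pi i$. The sum of the other terms does not depend on the choice of coordinates on the space of solutions. Since $d\operatorname{Li}_2(X)=-\ell\,(m\,da-n\,db)$, we have
$$(a+n\ell)\,d(b+m\ell)-a\,db=d\big(\operatorname{Li}_2(X)+ma\ell+\tfrac12mn\ell^2\big).$$
Therefore, on $|X|<1$,
$$\tau^-(t,a,b)=C(\hbar)\,\exp\left(\frac{\operatorname{Li}_2(X)+ma\ell+\frac12mn\ell^2}{2\pi i}\right)\tau^+(t,a+n\ell,b+m\ell).\tag{12}$$
The functions $\tau^\pm$ are homogeneous of the same weight under positive scalings of $(t,\nu,\rho,\hbar)$, and $a,b$ are invariant. So $C(\hbar)$ is constant along the ray $\arg\hbar=\vartheta_0$.

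Now let $\hbar\to0$ along this ray at $(t,\nu,v)=(t_*,\nu_*,0)$. Then $X$ and $\ell$ are exponentially small. The quantity $a$, and the logarithmic derivatives of $\tau^+$ on $\mathcal U$, grow at most polynomially in $1/\hbar$. Also $\tau^-/\tau^+\to1$, since both are Borel sums of the same formal series. Hence $C=1$.

**Step 3: Fourier coefficients.** Under the transform $f\mapsto\sum_ke^{kb}f(a+2\pi ik)$, the operator $e^{\mathsf d}$ becomes multiplication by $X$, and $\mathsf d$ becomes
$$\mathsf D=ma+2\pi i(n\partial_a+m\partial_b).$$
This operator commutes with $X$. Define polynomials $P_N$ by
$$\exp\left(\frac{\operatorname{Li}_2(X')+d\log(1-X')}{2\pi i}\right)=\sum_{N\geq0}P_N(d)\,X'^N.$$

On the right of (12), replace $X$ by an independent variable $X'$, and $\ell$ by $\log(1-X')$. The result is holomorphic for $|X'|<1$ and entire in $(t,a,b)$. As Taylor series in $\ell$,
$$e^{\ell\mathsf D/2\pi i}\tau^+=e^{(ma\ell+mn\ell^2/2)/2\pi i}\,\tau^+(t,a+n\ell,b+m\ell).$$
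So its Taylor series in $X'$ is $\sum_NX'^NP_N(\mathsf D)\tau^+$. Setting $X'=X$ gives
$$\tau^-=\sum_NX^NP_N(\mathsf D)\,\tau^+,$$
locally uniformly on $|X|<1$.

Average over $b\in b_0+[0,2\pi i]$, on which $|X|$ is constant. This gives
$$\mathcal Z^-=\sum_Ne^{N\mathsf d}P_N(\mathsf d)\,\mathcal Z^+.$$
If $n\ne0$, a suitable $b_0$ makes $|X|<1$ for any given $a$. If $n=0$, the condition is $|e^{ma}|<1$.

Finally, $\Psi_j$ depends only on the solution of $P_{\rm I}$. So (12) also holds for $\tau^\pm\Psi_j$, and the same argument gives the formula for $\mathcal X_j^\pm$. ∎
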